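\documentclass[a4paper]{revtex4}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{\large\bf Stable scalar field collapse without symmetry in Gauss-Bonnet gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Scalar-Einstein-Gauss-Bonnet theory with exponential coupling and potential has homogeneous collapsing solutions with scale factor $(t_0-t)^p$. We determine which of those free of ghost and gradient instabilities survive small perturbations with no symmetry. For $p<1/3$ they are nonlinearly stable, with no smallness condition on the coupling. The perturbed evolution stays strongly hyperbolic, becomes isotropic, forms trapped surfaces and ends in a spacelike curvature singularity, where the Gauss-Bonnet term is of leading order. For $p>1/3$ they are unstable. For zero potential and an explicit range of couplings, the same singularity forms from weakly coupled, asymptotically flat data without trapped surfaces, and from all nearby data.
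\end{abstract}
\maketitle

\section{Introduction}

Since the work of Oppenheimer and Snyder \cite{OS}, exact homogeneous solutions have shaped our picture of gravitational collapse. Such a solution describes a physical end state only if it survives when the symmetry is broken. For a scalar field in general relativity this is now well understood. Rodnianski and Speck proved that the Friedmann singularity is stable \cite{RS}, and the result has been extended to Kasner singularities \cite{FRS} and localized in space \cite{BO,FG}. Beyer, Garfinkle, Isenberg and Oliynyk \cite{BGIO} proved stability and isotropization for steep negative potentials, confirming the mechanism described in \cite{EWST}.

Higher curvature terms should matter most near the singularity, but much less is known when they are present. Banerjee and Paul \cite{BP} studied a scalar field coupled exponentially to the Gauss-Bonnet (GB) invariant. They showed that a homogeneous power law solution, of the type found in \cite{NOS}, collapses to a curvature singularity after an apparent horizon has formed, and they matched it to a generalized Vaidya metric. Chakrabarti treated a quadratic coupling \cite{Chak}. Later phase space studies \cite{MLP,GPT} and rigorous global results \cite{HLW,HL} also assume homogeneity. Simulations of spherical collapse show that the equations can cease to be hyperbolic while the fields are still regular \cite{RP,HRY}.

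Without symmetry, Kov\'acs and Reall proved well-posedness locally in time and at weak coupling \cite{KR}. For a different theory, with constant GB coupling in five and six dimensions, Suryaatmadja removed the weak coupling assumption near spherical solutions and proved that marginal spheres can form \cite{Sur}. These results do not follow a non-symmetric solution up to a singularity. We therefore ask:
\begin{enumerate}
\item Which of the collapsing solutions of \cite{BP} are stable under perturbations with no symmetry?
\item Is the perturbed singularity still hidden?
\item Can it form from an isolated, weakly coupled cloud that is initially untrapped?
\end{enumerate}

To our knowledge, the answers below give the first proof of stable singularity formation without symmetry in this theory. Three ideas are borrowed. The gauge with two auxiliary cones and the bilinear form used to symmetrize it come from \cite{KR}. The use of damping gauge terms and of a local extension of the data follows Ringstr\"om \cite{Ring}. The interpolation between a growing high norm and a bounded low norm follows \cite{FRS}.

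Section II describes the model. Section III gives the exact solutions and the stability theorem, whose proof is completed in section IV. Section V concerns visibility, section VI the exterior, and section VII concludes.

\section{The model}

In units $8\pi G_N=1$ the action is
\begin{equation}
S=\int d^4x\sqrt{-g}\Big[\tfrac12R-\tfrac12(\nabla\Phi)^2-V(\Phi)-\xi(\Phi)\mathcal G\Big],\qquad
V=V_0e^{-\lambda\Phi},\quad \xi=\xi_0e^{\lambda\Phi},
\end{equation}
where $\lambda>0$ and $\mathcal G=\frac14\delta^{abcd}_{efgh}R_{ab}{}^{ef}R_{cd}{}^{gh}$. Reference \cite{BP} uses the exponent $2$. With $C_a{}^b=\delta_a^b+8\nabla_a\nabla^b\xi$, the field equations are
\begin{align}
E^a{}_b&\equiv-\tfrac14\delta^{acde}_{bfgh}\,C_c{}^fR_{de}{}^{gh}-\nabla^a\Phi\nabla_b\Phi+\delta^a_b\big[\tfrac12(\nabla\Phi)^2+V\big]=0,\label{Eg}\\
E_\Phi&\equiv\Box\Phi-V'-\xi'\mathcal G=0.\label{Ephi}
\end{align}
Since $\delta S=\int\sqrt{-g}\,(-\frac12E^{ab}\delta g_{ab}+E_\Phi\delta\Phi)$, all fields satisfy the identity
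\begin{equation}
\nabla_aE^{ab}=-E_\Phi\nabla^b\Phi.\label{bianchi}
\end{equation}
For constant $\Omega>0$, solutions are mapped to solutions by
\begin{equation}
(g,\Phi)\mapsto\big(\Omega^2g,\ \Phi+(2/\lambda)\ln\Omega\big).\label{scaling}
\end{equation}

Initial data consist of the induced metric $g_{ij}$, the expansion tensor $K_{ij}$, the field $\Phi$ and its normal derivative $\Pi$. In $E^0{}_b$ the indices $c,d,e$ of (\ref{Eg}) are all tangential. By the Gauss-Codazzi relations, the equations $E^0{}_b=0$ are thus constraints on the data alone.

For the metric $-dt^2+a^2(t)\,d\mathbf x^2$ put
\[
H=\dot a/a,\qquad \epsilon=-\dot H/H^2,\qquad \chi=\dot\Phi/H,\qquad \nu=8\xi'H^2,\qquad \mu=8H\dot\xi=\nu\chi,
\]
and
\begin{equation}
G_T=1-\mu,\quad F_T=1-8\ddot\xi,\quad G_S=1+\frac{3\nu^2}{2G_T},\quad
F_S=1+\frac{2\nu^2(1-\epsilon)}{G_T}-\frac{\nu^2F_T}{2G_T^2}.
\end{equation}
Equation (\ref{Eg}) reduces to
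\begin{equation}
3G_T=\tfrac12\chi^2+V/H^2,\qquad 2\epsilon G_T=\chi^2+F_T-G_T,\label{fried}
\end{equation}
and (\ref{Ephi}) follows from (\ref{bianchi}) when $\dot\Phi\ne0$.

We call such a solution \emph{healthy} if $G_T$, $F_T$ and $F_S$ are positive. These are the usual conditions for the absence of ghost and gradient instabilities \cite{KYY}. As derived in section IV, tensor and scalar waves have squared speeds $c_T^2=F_T/G_T$ and $c_S^2=F_S/G_S$.

\section{Exact solutions: stable and unstable collapse}

Let $\tau=t_0-t$, and let $p$ and $\ell$ be positive constants. The fields
\begin{equation}
a=\ell\,(\tau/\ell)^p,\qquad \Phi=(2/\lambda)\ln(\tau/\ell)\label{power}
\end{equation}
have $\epsilon=1/p$, $\chi=2/(\lambda p)$, $\mu=16p\,\xi_0/\ell^2$ and $F_T=1-\mu\epsilon$. They solve (\ref{fried}) if and only if
\begin{equation}
4/\lambda^2=2p-\mu p(1+p),\qquad V_0\ell^2=3p^2(1-\mu)-2/\lambda^2.\label{relations}
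\end{equation}
For $\lambda=2$ and $\ell=1$ these are the solutions of \cite{BP}.

When $\xi_0=0$ we get $V_0\ell^2=p(3p-1)$, so in general relativity $p<1/3$ requires a negative potential. The GB term removes this restriction. For example,
\[
\lambda=2,\qquad \ell=1,\qquad V_0=\tfrac3{98},\qquad \xi_0=-\tfrac{49}{192},\qquad p=\tfrac27
\]
is a healthy solution, with $\mu=-7/6$, $c_T^2=61/26$ and $c_S^2=33/52$.

To describe perturbations, set
\[
\tau=\ell e^{-s},\qquad q=1-p,\qquad e_0=\partial_s,\qquad e_i=e^{-qs}\partial_i .
\]
The frame $\tau^{-1}e_a$ is orthonormal for (\ref{power}), and $[e_0,e_i]=-qe_i$. Components will refer to this orthonormal frame. A general configuration is described by $u=(h_{ab},\varphi)$, where
\[
g_{ab}=\eta_{ab}+h_{ab},\qquad \Phi=-2s/\lambda+\varphi .
\]
Data are given at $s=0$ on a ball $|\mathbf x|\le r_0$. We denote by $\Delta$ their distance from the data of (\ref{power}), measured in the Sobolev space $H^{N+2}$ for $(g_{ij},\Phi)$ and in $H^{N+1}$ for $(K_{ij},\Pi)$.

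\begin{theorem}
Suppose that (\ref{power}) is a healthy solution.

(a) Let $p<1/3$ and $c=p^{-1/2}$, and fix $r_0>c/q$ and $0<\delta<1-3p$. There are $N$, $\Delta_0>0$ and $C$ with the following property. All smooth data that satisfy the constraints and have $\Delta\le\Delta_0$ develop into a smooth solution of (\ref{Eg}), (\ref{Ephi}) on
\[
\mathcal D=\big\{0\le s<\infty,\ |\mathbf x|<r_0-(c/q)(1-e^{-qs})\big\}.
\]
In the gauge of section IV this solution is unique, the equations are strongly hyperbolic along it, and all characteristic speeds are below $c$. For some $h^\infty_{ij}(\mathbf x)=O(\Delta)$,
\begin{equation}
|h_{0a}|+|h_{ij}-h_{ij}^\infty|+|\varphi|+|e_au|+|e_ae_bu|\le C\Delta\,(\tau/\ell)^{\delta}.\label{decay}
\end{equation}
With errors of the same order, as $\tau\to0$,
\begin{equation}
\tau K^i{}_j\to-p\,\delta^i_j,\qquad
\tau^4R_{abcd}R^{abcd}\to12p^2\big[p^2+(1-p)^2\big],\qquad
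\tau^4\mathcal G\to24p^3(p-1).\label{limits}
\end{equation}

(b) Let $T=\ell e^{\lambda\Phi/2}$, so that $(TK^i{}_j,\dot T)=(-p\,\delta^i_j,-1)$ on (\ref{power}). If $p>1/3$, there are homogeneous solutions with arbitrarily small $\Delta$ for which $(TK^i{}_j,\dot T)$ leaves a fixed neighbourhood of this value. If $p=1/3$, there are such solutions for which it does not converge to this value at any rate $T^\delta$ with $\delta>0$.
\end{theorem}

Data without symmetry are plentiful. At (\ref{power}), the linearized constraints act on a conformal factor as a nonzero multiple of the Laplacian. They act on the longitudinal trace-free part of $K_{ij}$ as a nonzero multiple of the vector Laplacian. Both operators are invertible on the ball with Dirichlet conditions. By the implicit function theorem, these two parts can be adjusted to turn any small perturbation into a solution of the constraints.

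We prove (b) first. For a diagonal homogeneous metric with lapse $\mathcal N$ and scale factors $a_i$, integration by parts reduces the Lagrangian to
\begin{equation}
L=\mathcal N a_1a_2a_3\Big[-\sum_{i<j}H_iH_j+\tfrac12\Pi^2-V+8\xi'\,\Pi H_1H_2H_3\Big],\qquad H_i=\frac{\dot a_i}{\mathcal Na_i},\quad \Pi=\frac{\dot\Phi}{\mathcal N}.\label{mini}
\end{equation}
Take $\mathcal N=1$. The velocity Hessian of $L$ is nondegenerate near (\ref{power}), since $G_TG_S\ne0$. The difference of the momenta of $\ln a_1$ and $\ln a_2$ is conserved:
\[
I=a_1a_2a_3\,(H_1-H_2)(1-8\dot\xi H_3).
\]
The derivatives of the constraint with respect to $H$ and $\Pi$ are nonzero multiples of $2-3\mu$ and $3\mu+\chi^2$, which cannot both vanish. Hence there are data with $I\ne0$ arbitrarily close to (\ref{power}).

Let $p>1/3$ and choose a small $\sigma>0$ with $3(p-\sigma)>1+\sigma$. Suppose that $|TH_i+p|\le\sigma$ and $|\dot T+1|\le\sigma$ throughout the evolution. Then the solution continues until $T=0$, and
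\[
\frac{d\ln(a_1a_2a_3)}{d\ln T}\ge\frac{3(p-\sigma)}{1+\sigma}>1 .
\]
Thus $a_1a_2a_3/T\to0$, while $T(H_1-H_2)$ and $\dot\xi H_3=2\xi_0\ell^{-2}\dot T\,TH_3$ stay bounded. This forces $I=0$, a contradiction. If $p=1/3$, convergence at a rate $T^\delta$ would keep $a_1a_2a_3/T$ bounded while $T(H_1-H_2)\to0$. Again $I=0$. This proves (b).

\section{Perturbed solutions: collapse without symmetry}

We now prove (a). By (\ref{scaling}), $\tau^2E^{ab}$ and $\tau^2E_\Phi$ are smooth functions of $(u,e_au,e_ae_bu)$ with no explicit dependence on $s$ or $\mathbf x$. Each spatial derivative therefore comes with the decaying factor $e^{-qs}$. To exploit this we need a gauge that is strongly hyperbolic and has no growing homogeneous modes.

\subsection{The gauge}

Choose $0<\tilde c<\hat c<\min(1,c_T,c_S)$. Let $\tilde\eta^{ab}=\mathrm{diag}(-1,\tilde c^2,\tilde c^2,\tilde c^2)$, define $\hat\eta^{ab}$ in the same way, and put $D_a=e_a+\delta_a^0$. Set
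\begin{align}
Z_a&=\tilde\eta^{bc}\big(e_bh_{ca}-\tfrac12e_ah_{bc}\big)-\tfrac32h_{0a}-3\lambda\varphi\,\delta_a^0,\\
Q^{ab}&=\hat\eta^{ac}\hat\eta^{bd}(D_cZ_d+D_dZ_c)-\hat\eta^{ab}\hat\eta^{cd}D_cZ_d .
\end{align}
The gauge condition is $Z_a=0$, with $h_{0a}=0$ initially. The reduced equations are
\begin{equation}
-\tfrac12\tau^2E^{ab}+Q^{ab}=0,\qquad \tau^2E_\Phi=0.\label{reduced}
\end{equation}
A constant $h_{ij}$ with $h_{0a}=\varphi=0$ solves (\ref{reduced}) exactly. Indeed, it is (\ref{power}) in linearly transformed coordinates, and it has $Z_a=0$.

\subsection{Hyperbolicity}

Replace $e_a$ by $k_a=(\omega,n_i)$, with $|n|=1$, in the highest derivatives of the linearized equations. Then $\delta R_{ab}{}^{cd}$ becomes $-2k_{[a}k^{[c}h_{b]}{}^{d]}$. The principal symbol $P(k)$ of $(-\frac12E^{ab},E_\Phi)$ is the symmetric $11\times11$ matrix whose quadratic form on $v=(h,\varphi)$ is
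\begin{equation}
v\cdot Pv=-\tfrac14\delta^{abcd}_{efgh}k_ak^eC_b{}^fh_c{}^gh_d{}^h
+2\xi'\varphi\,\delta^{abcd}_{efgh}k_ak^eh_b{}^fR_{cd}{}^{gh}+k^ak_a\varphi^2 .\label{P}
\end{equation}
The symbol of (\ref{reduced}) is $\mathcal P=P+QZ$. Here $Z$ and $Q$ denote the symbols of the maps $u\mapsto Z_a$ and $Z_a\mapsto Q^{ab}$. For the gauge generator $JX=(k_aX_b+k_bX_a,0)$ one has
\begin{equation}
PJ=0,\qquad J^{\mathsf T}P=0,\qquad ZJ=(\tilde c^2-\omega^2)\,1,\qquad J^{\mathsf T}Q=2(\hat c^2-\omega^2)\,\hat\eta .\label{ids}
\end{equation}
These identities hold for all fields, whether or not they solve any equation.

Write $\mathcal P=\mathcal P_2\omega^2+\mathcal P_1\omega+\mathcal P_0$, and similarly for $P$. A \emph{symmetrizer} of a matrix is a positive definite inner product in which that matrix is symmetric.

\begin{lemma}
For all fields whose derivatives up to second order are close to those of a healthy Friedmann solution, $\mathcal P_2$ is invertible. The matrix
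\[
M(v,w)=\big(w,\,-\mathcal P_2^{-1}(\mathcal P_1w+\mathcal P_0v)\big)
\]
has a symmetrizer that depends smoothly on the fields and on $n$. Its eigenvalues are $\pm\tilde c$, $\pm\hat c$ and real numbers close to $\pm c_T$, $\pm c_S$.
\end{lemma}

\noindent\emph{Proof.} On the Friedmann solution,
\[
C_a{}^b=\mathrm{diag}(F_T,G_T,G_T,G_T),\qquad R_{ij}{}^{kl}=H^2\delta^{kl}_{ij},\qquad R_{0i}{}^{0j}=(1-\epsilon)H^2\delta_i^j .
\]
Take $n=(0,0,1)$ and let $Y$ be the subspace $h_{0a}=0$. Write the transverse block as $h_{AB}=\zeta\delta_{AB}+\gamma_{AB}$, with $\gamma$ trace-free. On $Y$, (\ref{P}) becomes
\begin{align}
v\cdot Pv={}&\tfrac14(F_T-G_T\omega^2)|\gamma|^2-\tfrac12G_T\omega^2(h_{13}^2+h_{23}^2)+\omega^2h_{33}(G_T\zeta-\nu\varphi)\nonumber\\
&+\tfrac12(G_T\omega^2-F_T)\zeta^2+2\nu(1-\epsilon-\omega^2)\zeta\varphi+(1-\omega^2)\varphi^2 .\label{form}
\end{align}
The variable $h_{33}$ is a multiplier that imposes $\zeta=\nu\varphi/G_T$. The second line then equals $(F_S-G_S\omega^2)\varphi^2$. Hence
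\[
\det P|_Y\propto\omega^8(\omega^2-c_T^2)^2(\omega^2-c_S^2).
\]
For $\omega\ne0$ the range of $J$ is complementary to $Y$, and the associated change of basis has determinant proportional to $\omega^4$. In this basis, by (\ref{ids}), the Schur complement of the block $J^{\mathsf T}QZJ$ in $\mathcal P$ is $P|_Y$. Therefore, with a nonzero constant of proportionality,
\begin{equation}
\det\mathcal P\propto(\omega^2-\tilde c^2)^4(\omega^2-\hat c^2)^4(\omega^2-c_T^2)^2(\omega^2-c_S^2).\label{det}
\end{equation}
The degree is $22$, so $\mathcal P_2$ is invertible.

Now take nearby fields. By (\ref{ids}), the range of $J$ lies in the kernel of $\mathcal P$ at $\omega=\pm\tilde c$, and in the kernel of $\mathcal P^{\mathsf T}$ at $\omega=\pm\hat c$. Each of these eigenvalues of $M$ thus has four independent eigenvectors. By (\ref{det}) and continuity, its algebraic multiplicity is at most four. These eigenvalues are therefore semisimple, with smooth spectral projectors, and we use the Euclidean product on their eigenspaces.

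The other six eigenvalues form two groups, near $\pm\{c_T,c_T,c_S\}$. Their spectral subspaces $W^\pm$ are real, three-dimensional and smooth in the parameters. Take a vector in $W^\pm$, and let $v(\sigma)$ be the first component of its image under $e^{\sigma M}$. Then $\mathcal Pv=0$, with $\omega$ replaced by $\partial_\sigma$. Applying $J^{\mathsf T}$ gives $(\hat c^2-\partial_\sigma^2)Zv=0$. But $Zv$ is an exponential polynomial whose exponents differ from $\pm\hat c$. So $Zv=0$, and hence $Pv=0$.

Following \cite{KR}, consider the symmetric form
\[
\big\langle(v,w),(\bar v,\bar w)\big\rangle=v\cdot P_1\bar v+v\cdot P_2\bar w+w\cdot P_2\bar v .
\]
The equation $Pv=0$ just proved shows that on $W^\pm$
\[
\big\langle(v,w),M(\bar v,\bar w)\big\rangle=w\cdot P_2\bar w-v\cdot P_0\bar v,
\]
which is symmetric. It remains to show that the form is definite on $W^\pm$. By continuity it suffices to do so on the Friedmann solution.

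There $W^\pm$ is spanned by eigenvectors $(v,\omega v)$ with $v=y+JX$. Here $y$ lies in the kernel of (\ref{form}), and $X$ is fixed by $Zv=0$. Eigenvectors with different eigenvalues are orthogonal. Differentiating $PJ=0$ in $\omega$ and using $Py=0$, we find on each eigenspace
\[
\big\langle(v,\omega v),(v,\omega v)\big\rangle=v\cdot(\partial_\omega P)v=y\cdot(\partial_\omega P)y=-\omega\big(\tfrac12G_T|\gamma|^2+2G_S\varphi^2\big).
\]
Since $y$ is determined by $(\gamma,\varphi)$, the form $\mp\langle\,,\rangle$ is positive definite on $W^\pm$. This includes the case $c_T=c_S$. The orthogonal sum of the products so obtained is the required symmetrizer. \hfill$\square$\\

By the implicit function theorem, near $u=0$ we can write (\ref{reduced}) as $e_0^2u=f(U)$. Here
\[
U=(u,u_a,u_{ka}),\qquad u_a=e_au,\qquad u_{ka}=e_ke_au,
\]
and $f$ depends on $u_{ki}$ through its symmetric part. Treating the components of $U$ as independent unknowns gives
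\begin{align}
&e_0u=u_0,\qquad e_0u_0=f,\qquad e_0u_k=u_{k0}-qu_k,\qquad e_0u_{ki}=e_iu_{k0}-2qu_{ki},\nonumber\\
&e_0u_{k0}=f_{u_{ja}}e_ju_{ka}+f_uu_k+f_{u_a}u_{ka}-qu_{k0},\label{first}
\end{align}
where subscripts on $f$ are partial derivatives. This system has the form
\begin{equation}
\partial_sU=e^{-qs}A^i(U)\partial_iU+\mathcal F(U).\label{system}
\end{equation}
For each $k$, the matrix $A^in_i$ acts as $M$ on the invariant subspace $(u_{ki},u_{k0})=(n_iv,w)$. It acts as zero on the quotient by these three subspaces. Since $M$ is invertible, the zero eigenvalue is semisimple, with a smooth projector. Thus $A^in_i$ has a smooth symmetrizer for small $U$.

\subsection{Homogeneous modes}

Split $U=(y,z)$, where $y=(h_{ij})$ and $z$ collects all other components. The constant solutions noted after (\ref{reduced}) give $\mathcal F(y,0)=0$.

\begin{lemma}
All eigenvalues of $\partial_z\mathcal F_z(0)$ have real part at most $-(1-3p)$.
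\end{lemma}

\noindent\emph{Proof.} Let $\mathcal L$ be the matrix, acting on $(u,u_0)$, of the linearization of (\ref{reduced}) for fields independent of $\mathbf x$. By (\ref{first}), $\mathcal F'(0)$ is block triangular, with diagonal blocks $\mathcal L$, $\mathcal L-q$ and $-2q$. Since $q>1-3p$, it suffices to bound the eigenvalues of $\mathcal L$ modulo constant $h_{ij}$. We find them by passing to successively smaller invariant spaces of solutions.

\emph{Gauge violation.} For homogeneous perturbations $E^{0i}=0$ identically. So $Q^{0i}=0$, which reads $(\partial_s+1)Z_i=0$. Moreover $Q^{00}=(\partial_s+1)Z_0$ and $Q^{ij}=\hat c^2\delta^{ij}Q^{00}$. By (\ref{bianchi}), $\tau^{-2}Q^{ab}$ is conserved like the stress tensor of a fluid, so
\[
Q^{00}\propto\tau^2a^{-3(1+\hat c^2)} .
\]
The resulting eigenvalues are $-1$ and $-2+3p(1+\hat c^2)$. Both are below $-(1-3p)$.

\emph{Physical modes.} If $Z_a=0$, the perturbation solves the linearization of (\ref{Eg}), (\ref{Ephi}). Remove $\varphi$ and $h_{0i}$ by a homogeneous gauge transformation. This leaves a lapse $1+\alpha$, a scale factor $a(1+\beta)$ and a trace-free perturbation $\hat h_{ij}$, each component of which is diagonal in a suitable basis. Linearizing the equations of (\ref{mini}) gives
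\begin{gather*}
\big(\tfrac12\chi^2-3+6\mu\big)\alpha+3\big(1-\tfrac32\mu\big)\frac{\dot\beta}{H}=0,\\
\frac{d}{dt}\Big\{a^3H\Big[\big(1-\tfrac32\mu\big)\alpha-G_T\frac{\dot\beta}{H}\Big]\Big\}=0,\qquad
\frac{d}{dt}\big(a^3G_T\,\partial_t\hat h_{ij}\big)=0 .
\end{gather*}
The two combinations of $\alpha$ and $\dot\beta/H$ have determinant $-\frac12\chi^2G_TG_S\ne0$. Since $a^3H\propto\tau^{3p-1}$, the quantities $\alpha$, $\partial_s\beta$ and $\partial_s\hat h_{ij}$ are all multiples of $e^{-(1-3p)s}$.

\emph{Gauge modes.} Suppose that these quantities vanish as well. Up to a constant $h_{ij}$, the perturbation then consists of a shift $h_{0i}$ and the Lie derivative along a vector field $X(s)\partial_s$:
\[
h_{00}=2X-2\partial_sX,\qquad h_{ij}=-2pX\delta_{ij},\qquad \varphi=-2X/\lambda .
\]
The conditions $Z_a=0$ become
\[
\big(\partial_s+\tfrac32\big)h_{0i}=0,\qquad \partial_s^2X+(2+3p\tilde c^2)\partial_sX+3X=0 .
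\]
Since $0<3p\tilde c^2<1$, all the exponents have real part below $-1$. If $X$ and $h_{0i}$ also vanish, only the constant $h_{ij}$ is left. \hfill$\square$

\subsection{The nonlinear estimate}

We use three standard facts about first order systems on $\mathbb R^3$ with a smooth symmetrizer \cite{Taylor,Met,Rauch}.
\begin{enumerate}
\item Smooth compactly supported data have a unique local solution, which lies in every Sobolev space. It continues as long as it stays in a compact part of the domain of the symmetrizer and its Lipschitz norm stays bounded.
\item Solutions of a linear system $\partial_sw=A^i\partial_iw+A_0w+r$ satisfy
\begin{equation}
\|w(s)\|_{L^2}\le Ce^{\Gamma s}\|w(0)\|_{L^2}+C\int_0^se^{\Gamma(s-\sigma)}\|r(\sigma)\|_{L^2}\,d\sigma .\label{L2}
\end{equation}
The constants depend only on a bound for $A_0$, Lipschitz bounds for $A^i$ and the symmetrizer, and a lower bound for the symmetrizer.
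\item Such a linear system with smooth coefficients has local uniqueness across hypersurfaces that are spacelike for its characteristic cone.
\end{enumerate}

\begin{lemma}
Let $0<\delta<1-3p$. There is an $N$ such that, for smooth compactly supported data with $\Delta_1=\|U(0)\|_{H^N}$ small enough, the solution of (\ref{system}) exists for all $s\ge0$ and
\[
\|U\|_{H^4}\le C\Delta_1,\qquad \|z\|_{H^4}+\|\partial_sy\|_{H^4}\le C\Delta_1e^{-\delta s}.
\]
\end{lemma}

\noindent\emph{Proof.} Assume that $\|U\|_{H^4}\le B\Delta_1$ on some interval $[0,s_1]$. We will choose first $N$, then $B\ge2$, and last $\Delta_1$.

Each spatial derivative $w$ of $U$ of order at most $N$ satisfies
\[
\partial_sw=e^{-qs}A^i(U)\partial_iw+\mathcal F'(0)w+r .
\]
Moser's inequalities give $\|r\|_{L^2}\le C_NB\Delta_1\|U\|_{H^N}$. For $B\Delta_1$ small, the constants in (\ref{L2}) are independent of $N$ and $B$. Gronwall's inequality then yields
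\begin{equation}
\|U\|_{H^N}\le C\Delta_1e^{(\Gamma+1)s}.\label{top}
\end{equation}

Put $\theta=1/(N-4)$ and choose $N$ so that $(\Gamma+1)\theta\le2p$. Interpolating between $H^4$ and $H^N$, and using $q-2p=1-3p$, we obtain
\begin{equation}
\|e^{-qs}A^i\partial_iU\|_{H^4}\le Ce^{-qs}\|U\|_{H^5}\le CB^{1-\theta}\Delta_1e^{-(1-3p)s}.\label{force}
\end{equation}

Because $\mathcal F(y,0)=0$ and $H^4$ is an algebra,
\[
\|\mathcal F_z(U)-\partial_z\mathcal F_z(0)z\|_{H^4}\le CB\Delta_1\|z\|_{H^4},\qquad \|\mathcal F_y(U)\|_{H^4}\le C\|z\|_{H^4}.
\]
Fix $\delta'$ with $\delta<\delta'<1-3p$. By Lemma 2, the matrix $\exp(s\,\partial_z\mathcal F_z(0))$ is $O(e^{-\delta's})$. Take $\Delta_1$ so small that $CB\Delta_1\le\delta'-\delta$. Duhamel's formula, (\ref{force}) and Gronwall's inequality give
\[
\|z\|_{H^4}\le CB^{1-\theta}\Delta_1e^{-\delta s}.
\]
The equation for $y$ gives the same bound for $\partial_sy$.

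Hence $\|U\|_{H^4}\le CB^{1-\theta}\Delta_1$, with $C$ independent of $B$. For large $B$ this is at most $\frac12B\Delta_1$, which improves the assumption. The lemma follows by continuity and the continuation criterion. \hfill$\square$

\subsection{Return to the field equations}

Given data on the ball, put $h_{0a}=0$ and determine $e_0h_{0a}$ from $Z_a=0$. Extend $(u,e_0u)$ smoothly to $\mathbb R^3$, with compact support and comparable norms. The extension need not satisfy the constraints. Define $U(0)$ by differentiation, so that $\Delta_1\le C\Delta$, and apply Lemma 3.

We first check that this solution of (\ref{first}) solves (\ref{reduced}). We have $(e_0+2q)(u_{ki}-e_iu_k)=0$, so $u_{ki}=e_iu_k$. Put
\[
d_k=e^{qs}u_k-\partial_ku,\qquad d_{jk}=\partial_jd_k-\partial_kd_j .
\]
Subtracting the derivative of $e_0^2u=f$ from the last equation of (\ref{first}), multiplied by $e^{qs}$, gives
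\[
e_0^2d_k=f_ud_k+f_{u_0}e_0d_k+e^{-qs}\big(f_{u_j}d_{jk}+f_{u_{ja}}e_ad_{jk}\big).
\]
Take the curl and use $\partial_ld_{jk}-\partial_kd_{jl}=\partial_jd_{lk}$. The result is $e_0^2d_{lk}=f_{u_{ja}}e_je_ad_{lk}$, plus terms linear in $(d_k,e_0d_k,d_{jk},e_ad_{jk})$. These four quantities thus solve a homogeneous linear system with the same principal blocks as (\ref{first}). They vanish initially, so they vanish identically by (\ref{L2}). Hence $U$ consists of the derivatives of $u$, and $u$ solves (\ref{reduced}).

Next, (\ref{bianchi}) and (\ref{reduced}) give $\nabla_a(\tau^{-2}Q^{ab})=0$. This is a homogeneous linear wave system for $Z_a$, with principal part $\hat\eta^{bc}e_be_cZ_a$. On the initial ball $Z_a=0$. The constraints give $Q^{0a}=0$ there, which then says that $e_0Z_a=0$. Since $\hat c<c$, it follows that $Z_a=0$ on $\mathcal D$. So (\ref{Eg}) and (\ref{Ephi}) hold on $\mathcal D$.

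For a healthy power law with $\epsilon=1/p>3$,
\[
c_S^2\le1,\qquad c_T^2=\frac{1-\mu\epsilon}{1-\mu}<\epsilon=c^2 .
\]
For small $\Delta$, the speed of light and all characteristic speeds are therefore below $c$, and the lateral boundary of $\mathcal D$ is spacelike. Local uniqueness, applied to the difference of two solutions, shows that the solution on $\mathcal D$ is unique in our gauge. In particular, it does not depend on the extension.

Finally, (\ref{decay}) follows from Lemma 3, Sobolev embedding and $e_0^2u=f(U)=O(|z|)$. The left-hand sides in (\ref{limits}) are smooth functions of $(u,e_au,e_ae_bu)$. They take the stated values on every solution with constant $h_{ij}$, so (\ref{decay}) implies (\ref{limits}). This completes the proof of Theorem 1.

\section{Visibility of the singularity}

Gravitational waves can be faster than light in this theory, as in the example of section III. An apparent horizon for light is therefore not enough to show that the singularity is hidden. We use instead the bound $c$, which applies to every signal.

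Consider a solution from Theorem 1(a), and put
\[
\rho(s)=(c/q)e^{-qs},\qquad r_\infty=r_0-c/q>0 .
\]
Then $\mathcal D=\{|\mathbf x|<r_\infty+\rho(s)\}$. Between times $s_1$ and $s_2$, a signal covers a coordinate distance less than $\rho(s_1)-\rho(s_2)$.

It follows that no signal can leave the nonempty open region
\[
\mathcal B=\{|\mathbf x|<r_\infty-\rho(s)\}.
\]
An observer in $\mathcal B$ at the level $\tau$ reaches $\tau=0$ within proper time $C\tau$, and the Kretschmann scalar diverges there by (\ref{limits}). The past of any event of $\mathcal D$ lies in a compact subset of $\mathcal D$, on which the solution is smooth. Thus the singularity cannot be seen even from nearby. It is spacelike, in the sense that the pasts of two different end points $\mathbf x\ne\mathbf x'$ are disjoint for large $s$.

Trapped surfaces also form. By (\ref{decay}), a coordinate sphere of radius $\varrho\,e^{-qs}$ has null expansions
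\begin{equation}
\tau\,\theta_\pm=2\Big(-p\pm\frac1\varrho\Big)+O(\Delta)\Big(1+\frac1\varrho\Big).\label{theta}
\end{equation}
Both are negative when $\varrho=2/p$. So every world line $\mathbf x=\mathrm{const}$ with $|\mathbf x|<r_\infty$ is eventually surrounded by trapped spheres lying in $\mathcal B$.

These surfaces need not be present initially. For $p<1/3$ we have $\sqrt p<1-p$, so we may choose
\[
c/q<r_0<1/p .
\]
For small $\Delta$, (\ref{theta}) then gives $\theta_+>0$ on all centred spheres of the initial ball. Any closed surface in the ball touches one of these spheres from inside, at the point where $|\mathbf x|$ is largest. There its outward expansion is at least that of the sphere. Hence the initial ball contains no closed trapped surface.

\section{Matching of the interior data with an exterior geometry}

The junction conditions alone do not make a generalized Vaidya exterior a solution of (\ref{Eg}), (\ref{Ephi}). We therefore match at the level of the constraints. An asymptotically flat vacuum at finite $\Phi$ requires $V_0=0$, which we now assume.

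\begin{theorem}
Let $V_0=0$, $\xi_0<0$ and
\begin{equation}
6-\tfrac83\sqrt2<\lambda^2<6.\label{window}
\end{equation}
There are smooth solutions of the constraints on $\mathbb R^3$ with the following properties.

(a) Outside a compact set they are a static Schwarzschild slice with constant $\Phi$. They contain no closed trapped surface, and their GB terms are as small as desired relative to the Einstein terms.

(b) These data, and all smooth solutions of the constraints close enough to them on a certain central ball, have a development of that ball which stays strongly hyperbolic and contains a region as in Theorem 1(a) and section V. The exponent is $p=1/\epsilon_*$, where $\epsilon_*$ is the root in $(3,3+\sqrt2)$ of
\[
\lambda^2=\frac{2\epsilon_*^2(5-\epsilon_*)}{3(\epsilon_*-1)} .
\]
\end{theorem}

The range (\ref{window}) includes $\lambda=2$, for which $p\approx0.26$. The proof has three steps.

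\emph{The interior.} Consider contracting Friedmann solutions with $\chi>0$, and put $m=-\mu=8\lambda|\xi|\chi H^2$. Equations (\ref{fried}) give
\begin{equation}
\chi^2=6(1+m),\qquad c_T^2=2\epsilon-5,\qquad F_S=1-\frac{m^2(2\epsilon-3)}{4(1+m)^2}.\label{vac}
\end{equation}
Define
\[
\epsilon_0(m)=\frac{6+5m}{2+m},\qquad \Lambda(m)=\frac{2\epsilon_0}{\chi},\qquad\text{so that}\qquad \Lambda^2=\frac{2\epsilon_0^2(5-\epsilon_0)}{3(\epsilon_0-1)} .
\]
From the definitions of $F_T$ and $m$,
\[
F_T=1+m\epsilon+\frac{dm}{d\ln a},\qquad \frac{d\ln(m/\chi)}{d\ln a}=\lambda\chi-2\epsilon .
\]
With (\ref{vac}), the evolution reduces to
\begin{equation}
\frac1{2+m}\frac{dm}{d\ln a}=\epsilon-\epsilon_0=-\frac{4m(1+m)}{4+8m+5m^2}\,\epsilon_0\Big(1-\frac\lambda\Lambda\Big).\label{flow}
\end{equation}

The function $\epsilon_0(m)$ increases from $3$ to $5$, and
\[
\frac{d\ln\Lambda^2}{d\epsilon_0}=\frac2{\epsilon_0}-\frac4{(5-\epsilon_0)(\epsilon_0-1)}\le-\frac13 .
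\]
Also $\Lambda^2=6$ at $\epsilon_0=3$, and $\Lambda^2=6-\frac83\sqrt2$ at $\epsilon_0=3+\sqrt2$. So there is a unique $m_*>0$ with $\Lambda(m_*)=\lambda$, and $\epsilon_0(m_*)=\epsilon_*$. This fixed point of (\ref{flow}) is a solution (\ref{power}) with $p=1/\epsilon_*<1/3$. Every solution starting at $m_0\in(0,m_*)$ increases to $m_*$ as $a\to0$.

The whole orbit, including its end point, is healthy. On it $0\le1-\lambda/\Lambda<\frac12$, because $\lambda^2>3/2$. The fraction on the right of (\ref{flow}) is at most $m/(1+m)$. Therefore
\[
\frac52<\frac{6+5m}{2(1+m)}\le\epsilon\le\epsilon_0<3+\sqrt2 .
\]
By (\ref{vac}) we get $c_T^2>0$. Using $m/(1+m)=2(\epsilon_0-3)/(\epsilon_0-1)$, we also get
\[
F_S\ge\frac{2(\epsilon_0-2)\big[2-(\epsilon_0-3)^2\big]}{(\epsilon_0-1)^2}>0 .
\]

Normalize $a=1$ and $H=-1$ initially. The comoving Hubble radius $r_H=1/|\dot a|$ satisfies $\dot r_H=-(\epsilon-1)/a$ and falls from $1$ to $0$. We have $c_S\le1$, $\epsilon>5/2$ and $2\epsilon-5\le\frac13(\epsilon-1)^2$. So all speeds, including that of light, are below $\frac23(\epsilon-1)$. The domain of dependence of the ball $r\le\frac34$ therefore contains
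\begin{equation}
r<\tfrac1{12}+\tfrac23r_H(t).\label{core}
\end{equation}

\emph{The exterior.} Take a flat spatial metric and a constant $\Phi=\Phi_0$, equal to the initial interior value. Let $K^i{}_j=\mathrm{diag}(H_r,H_\theta,H_\theta)$ and
\[
\Pi=-\sqrt{6(1+m_0)}\;\psi(r).
\]
Here $\psi$ is smooth, $0\le\psi\le1$, $\psi=1$ for $r\le\frac34$, and $\psi=0$ for $r\ge\frac78$. With $b=8\xi'(\Phi_0)\Pi=m_0\psi$, the constraints from (\ref{Eg}) are
\begin{equation}
H_\theta^2+H_rH_\theta(2-3bH_\theta)=\tfrac12\Pi^2,\qquad
2(1-bH_\theta)\Big(\partial_rH_\theta+\frac{H_\theta-H_r}{r}\Big)=H_\theta^2\,\partial_rb .\label{constr}
\end{equation}
For $r\le\frac34$ they are solved by the Friedmann values $H_r=H_\theta=-1$. Eliminating $H_r$ leaves an ordinary differential equation for $H_\theta$, which is regular while $H_\theta<0$.

At $m_0=0$ this equation is $\partial_r(r^3H_\theta^2)=3r^2\psi^2$. Its solution satisfies $0<-rH_\theta\le\frac78$ on $[\frac34,\frac78]$. By continuous dependence, for small $m_0$ the solution exists on this interval and satisfies $0<-rH_\theta<1$.

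For $r\ge\frac78$, (\ref{constr}) gives $r^3H_\theta^2=2M_S$ with $M_S$ a positive constant. This is a Painlev\'e-Gullstrand slice of the Schwarzschild spacetime of mass $M_S$, lying in $r>2M_S$. Where $\Phi$ is constant and $\Pi=0$, the constraints are those of vacuum general relativity, so every spacelike Schwarzschild slice satisfies them. Write our slice as a graph of Schwarzschild time over $r$, and multiply its slope by a cutoff that vanishes for large $r$. The slice stays spacelike and becomes static.

All centred spheres have $\theta_+>0$, so the argument of section V excludes closed trapped surfaces. The data converge smoothly as $m_0\to0$, while $\xi'(\Phi_0)$ and $\xi''(\Phi_0)$ are $O(m_0)$. This proves (a). By (\ref{scaling}), a small $m_0$ is equivalent to a large cloud at any prescribed value of $\Phi_0$.

\emph{The evolution.} Fix such an $m_0$. At a late time $t_1$, rescale the interior solution by (\ref{scaling}) so that $\Phi=0$, and rescale the coordinates so that $a=\ell$. Since $m\to m_*$, these data converge to those of (\ref{power}) at $s=0$. Since $r_H\to0$, the region (\ref{core}) becomes arbitrarily large in the new coordinates. Choose $t_1$ so that it contains the ball of Theorem 1(a), and so that $\Delta<\Delta_0/2$ there.

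On the compact interval up to $t_1$, apply sections IV\,A, B and E with this healthy solution as background. Use the frame $(\partial_t,a^{-1}\partial_i)$, drop the factors of $\tau$, and replace $q$ by $H$ and $e^{-qs}$ by $1/a$. Choose $\tilde c<\hat c$ below all the physical speeds on the interval. The resulting system is symmetrizable and has the solution $U=0$. By the estimate (\ref{top}), small perturbations exist up to $t_1$ and remain small in $H^N$. They solve (\ref{Eg}), (\ref{Ephi}) in the region (\ref{core}).

The perturbed data at $t_1$ then have $\Delta<\Delta_0$, and Theorem 1(a) applies. The two pieces join smoothly. Indeed, the $\omega^2$ part of (\ref{form}) is nondegenerate, so in Gaussian coordinates the equations determine all time derivatives from the common data. This proves (b).

\section{Conclusion}

For healthy power law collapse in scalar-Einstein-Gauss-Bonnet gravity, $p=1/3$ is the exact threshold of stability. Below it, the curvature singularity found in \cite{BP} persists under all sufficiently small perturbations. It is spacelike and is preceded by trapped surfaces, and no signal escapes from its neighbourhood. Above the threshold, a small shear drives the solution away from the power law.

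The GB term matters to the end, since its relative size tends to the constant $\mu$. It allows a stable isotropic singularity with zero or positive potential, where the corresponding solutions of general relativity need a negative one. In the range (\ref{window}), this singularity forms from isolated, untrapped and weakly coupled data, and hyperbolicity is kept throughout the central region.

We have treated the action as an exact classical theory, and our results concern the development of the central ball. They do not determine whether the rest of the cloud stays hyperbolic, or whether the exterior has a complete null infinity.

\end{document}
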